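# Uniqueness of bounded solutions of the non-cutoff Boltzmann and Landau equations in general domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness and continuous dependence for weak solutions of the non-cutoff Boltzmann and Landau equations that stay close to a Maxwellian in a polynomially weighted $L^\infty$ norm. The result holds in every bounded $C^2$ domain, with inflow, diffuse or Maxwell boundary conditions, and for the Landau equation also with specular reflection. It covers all inverse power laws and the Coulomb potential. The initial data need no continuity and no compatibility with the boundary condition. Combined with known existence theorems, this gives global well-posedness in an $L^\infty$ framework in bounded domains.

## 1. Introduction

### 1.1 The problem

Let $Y=\partial_t+v\cdot\nabla_x$ and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. We study
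$$YF=Q(F,F)\quad\text{in }(0,T)\times\Omega\times\mathbb R^3,\tag{1.1}$$
where $\Omega$ is a bounded $C^2$ domain of $\mathbb R^3$, the torus $\mathbb T^3$, or the channel $(-1,1)\times\mathbb T^2$. There are two cases.

**Boltzmann.** With $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$,
$$\langle Q(f,g),\varphi\rangle=\int Bf_*g\,(\varphi'-\varphi)\,d\sigma\,dv_*\,dv,\qquad B=|v-v_*|^\gamma b(\cos\theta).$$
Here $\sin\theta\,b(\cos\theta)\simeq\theta^{-1-2s}\mathbf 1_{\theta\le\pi/2}$, $0<s<1$ and $-1-2s\le\gamma\le2$. This includes every inverse power law, for which $\gamma=1-4s$.

**Landau.** Here $s=1$, $-3\le\gamma\le1$, $a(z)=|z|^\gamma(|z|^2I-z\otimes z)$, and
$$\langle Q(f,g),\varphi\rangle=-\int(\bar a\nabla g-\bar bg)\cdot\nabla\varphi\,dv,\qquad \bar a=a*f,\quad\bar b=\operatorname{div}\bar a .$$

Let $n$ be the outer normal, $\Sigma=(0,T)\times\partial\Omega\times\mathbb R^3$ and $\Sigma_\pm=\Sigma\cap\{\pm v\cdot n>0\}$. On $\Sigma_-$ we impose
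$$F=\mathcal RF+\Phi,\qquad \mathcal RF=\alpha_1F(v-2(v\cdot n)n)+\alpha_2\sqrt{2\pi}\,\mu\,\widetilde F,\qquad \widetilde F=\int_{v\cdot n>0}F\,v\cdot n\,dv.\tag{1.2}$$
The coefficients $\alpha_i(x)\ge0$ are Lipschitz, with $\alpha_1+\alpha_2\le1$. The datum $\Phi(t,x,v)$ is Hölder continuous, with any exponent and any Hölder seminorm. In the Boltzmann case we assume $\max\alpha_1<1$.

Inflow is the case $\alpha_1=\alpha_2=0$. Maxwell reflection with accommodation coefficient $\iota$ is the case $\alpha_1=1-\iota$, $\alpha_2=\iota$, $\Phi=0$.

### 1.2 Previous results

Duan, Liu, Sakamoto and Strain [DLSS] proved global existence, uniqueness and decay for both equations on the torus and in the channel. Their data lie in a Wiener algebra in the periodic variables. In the channel they need one more derivative, and the boundary condition is inflow or symmetric specular reflection. They list the $L^\infty_{x,v}$ framework, general bounded domains and diffuse reflection as open problems.

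*Existence* for small bounded data has since been proved on the torus [AMSY, SS, Ca]. In general domains it is due to Deng [De] for Boltzmann and to Carrapatoso and Mischler [CM] for Landau. The theorems of [De, CM] do not give uniqueness.

*Uniqueness* in general domains is known for the Landau equation with regular data. For specular reflection and differentiable data see [GHJO, DGY]. Ouyang and Wu [OW] treat inflow and diffuse reflection, for $C^5$ data with Gaussian decay that satisfy two compatibility conditions. To my knowledge, no uniqueness theorem is known for the non-cutoff Boltzmann equation in a general bounded domain.

Without a boundary, uniqueness for Boltzmann is known for Hölder data [HST], or when one solution has logarithmic regularity in $x$ [DS]. For very soft potentials it is also known in a class with pointwise derivative bounds [CNY]. For Landau-type equations see also [AGS, Wa].

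### 1.3 New results

Call $F$ a **$(k,\varepsilon)$-solution** if:

- $\|\langle v\rangle^k(F-\mu)\|_{L^\infty}\le\varepsilon$, and $F\ge0$ in the Boltzmann case;
- $\psi(v)F\in L^2((\tau,T)\times\Omega;H^s_v)$ for all $\psi\in C_c^\infty(\mathbb R^3)$ and $\tau>0$;
- (1.1) holds in distributions and the trace of $F$ satisfies (1.2).

We show in §4 that the trace exists and that $F\in C([0,T];L^2)$.

**Theorem 1.** There are $k>N>0$, depending only on the collision kernel, and $\varepsilon>0$, depending also on $\Omega,\alpha_1,\alpha_2$, with the following property. Let $F,G$ be $(k,\varepsilon)$-solutions of (1.1)–(1.2). If $F(0)=G(0)$, then $F=G$.

More generally, $m(t,x)=\|\langle v\rangle^{N+8}(G-\mu)\|_{H^s_v}^2$ is integrable, and
$$\sup_{t\le T}\|\langle v\rangle^N(F-G)(t)\|_{L^2}^4\le C\inf_{J\in\mathbb N}\Big(J\,\|\langle v\rangle^N(F-G)(0)\|_{L^2}^2+\int_0^{2^{-J}T}\!\!\int_\Omega m\Big),\tag{1.3}$$
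where $\mathbb N=\{1,2,\dots\}$ and $C$ is independent of $F,G$. In particular, solutions depend continuously on their initial data.

**Corollary 2 (global well-posedness).** In each of the following cases, a measurable $F_0\ge0$ generates exactly one global $(k,\varepsilon)$-solution, and (1.3) holds.

**(a)** *Boltzmann, bounded $C^3$ domain, $\gamma>-3/2$.* The norm $\|\langle v\rangle^l\mu^{-1/2}(F_0-\mu)\|_\infty$ is small, where $l$ is a large constant. The boundary condition is either

- Maxwell reflection with constant $\iota\in(0,1)$, and $F_0$ has the mass of $\mu$; or
- inflow with Hölder $\Phi\ge0$, and $\|e^{lt}\langle v\rangle^l\mu^{-1/2}(\Phi-\mu)\|_\infty$ is small.

The solution converges to $\mu$ exponentially in $L^2(\mu^{-1})$.

**(b)** *Landau, smooth bounded domain, Maxwell reflection with any smooth $\iota:\partial\Omega\to[0,1]$.* The norm $\|\langle v\rangle^{2k}(F_0-\mu)\|_\infty$ is small, and $F_0$ has the same conserved quantities as $\mu$. The solution converges to $\mu$ in $L^\infty$.

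**(c)** *Boltzmann, torus, $0<\gamma\le2-2s$.* The norm $\|\langle v\rangle^l(F_0-\mu)\|_\infty$ is small for a large constant $l\ge k$, and $F_0$ has the mass, momentum and energy of $\mu$.

*Proof.* By Theorem 1 we only need to quote existence.

In (a), [De, Theorems 1.1 and 1.2] give a nonnegative global weak solution with finite dissipation and the stated decay. Its norm $\sup_t\|\mu^{-1/2}(F-\mu)\|_\infty$ tends to zero with the size of the data.

In (b), [CM, Theorem 1.1] gives a global weak solution with finite dissipation and $\|\langle v\rangle^{2k}(F-\mu)\|_\infty\le C$. It satisfies $\|F(t)-\mu\|_\infty\le\Theta(t)\|\langle v\rangle^{2k}(F_0-\mu)\|_\infty$, where $\Theta$ is bounded and tends to zero. Interpolation gives smallness with weight $\langle v\rangle^k$.

In (c), the main theorem of [SS] gives a nonnegative global solution, smooth for $t>0$, with $\|\langle v\rangle^l(F-\mu)\|_\infty\le\varepsilon$. ∎

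The new contribution is Theorem 1; existence and decay are quoted. Our data may be discontinuous in $x$ but must be bounded in $v$, so our class and that of [DLSS] are not nested. We do not treat the Boltzmann equation with $\gamma+2s<-1$ or with pure specular reflection.

### 1.4 Method

The energy estimate for $h=F-G$ contains a term $\int\rho[h]^2m\,dx\,dt$, where $\rho[h]$ is a velocity average of $|h|$. For rough data $m$ is unbounded. We show that its mass on a space-time ball of radius $r$ at time $t$ is $O(\varepsilon^2r^3\log^{-3}(t/r))$, up to the boundary. A kinetic Hardy inequality then absorbs this term.

We use Widman's hole-filling idea, the polynomial-weight energy method of [HTT, AMSY], and a boundary weight modelled on [CM]. The multiplier in Lemma 8 is in the spirit of the Glimm–Bony interaction functionals. Controlling a potential through a Morrey condition goes back to Adams and Fefferman–Phong.

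## 2. Collision estimates

For functions of $v$, write
$$\|u\|_{a,j}=\|\langle v\rangle^ju\|_{H^a},\qquad |u|_j=\|\langle v\rangle^ju\|_\infty,\qquad \{f,g\}_j=\min\big(\|f\|_{0,j}|g|_j,\ |f|_j\|g\|_{0,j}\big).$$
Put $W=\langle v\rangle\langle v_*\rangle$ and
$$\rho[f]=\sup_v\int(1+|v-v_*|^{-1})\langle v_*\rangle^{10}|f_*|\,dv_*\lesssim\|f\|_{0,12}.$$

We quote two standard facts.

**(K1) Cancellation and coercivity** ([ADVW], [AMUXY2, §2]; for Landau, [Gu, CM]). Let $|F-\mu|_{10}$ be small, with $F\ge0$ in the Boltzmann case. Let $\mathcal D_F(u)$ be $\frac12\int BF_*(u'-u)^2$ or $\int(a*F)\nabla u\cdot\nabla u$, respectively. Then
$$\langle Q(F,u),u\rangle\le-\mathcal D_F(u)+C\|u\|_{0,\gamma/2}^2,\qquad \mathcal D_F(u)\ge c\|u\|_{s,\gamma/2}^2-C\|u\|_{0,\gamma/2}^2.$$

**(K2)** ([AMUXY1, Theorem 2.1]). For the Boltzmann operator with $\gamma=0$,
$$\|Q(f,g)\|_{H^{-s}}\lesssim\|\langle v\rangle^2f\|_{L^1}\|g\|_{s,2}.$$
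By approximation, $f$ may be a Dirac mass.

**Lemma 3.** $\ \|Q(f,g)\|_{-s,2}\lesssim\rho[f]\,\|g\|_{s,8}+\{f,g\}_8$.

*Proof.* For Landau this follows from
$$|\bar a|\lesssim\langle v\rangle^3\rho[f],\qquad|\bar b|\lesssim\langle v\rangle^2|f|_8,\qquad\|\bar b\|_{0,-4}\lesssim\|f\|_{0,8}.\tag{2.1}$$

For Boltzmann, fix $v_*$ and let $\mathcal J=\iint Bg(\varphi'-\varphi)\,d\sigma\,dv$. With balls centred at $v_*$, put
$$n_\lambda(u)^2=\|u\|_{L^2(B_{2\lambda})}^2+\lambda^{2s}[u]_{H^s(B_{2\lambda})}^2 .$$
Split $g$ smoothly into pieces $g_\lambda$ supported in $\lambda/2\le|v-v_*|\le2\lambda$, $\lambda\in2^{\mathbb Z}$. Since $|v'-v_*|\le|v-v_*|$, rescaling and (K2) give
$$|\mathcal J|\lesssim\sum_\lambda\lambda^\gamma n_\lambda(g_\lambda)\,n_\lambda(\varphi).$$
A term with $\lambda>1$ is $\lesssim\lambda^{\gamma+2s-6}\langle v_*\rangle^{10}\|g\|_{s,8}\|\varphi\|_{s,-2}$, and these terms are summable.

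For the terms with $\lambda\le1$, set $(\mathsf du)^2(v)=u(v)^2+\int|u(v)-u(z)|^2|v-z|^{-3-2s}dz$. We claim that
$$\sum_{\lambda\le1}\lambda^{-1-2s}n_\lambda(u)^2\lesssim\int(1+|v-v_*|^{-1})(\mathsf du)^2dv.\tag{2.2}$$
For the seminorms this is immediate. For $x_\lambda=\lambda^{-1/2-s}\|u\|_{L^2(B_{2\lambda})}$, Poincaré's inequality on $B_{4\lambda}$ gives
$$x_\lambda\le2^{s-1}x_{2\lambda}+C\lambda^{-1/2}[u]_{H^s(B_{4\lambda})}.$$
Since $s<1$, (2.2) follows.

Use $\lambda^\gamma\le\lambda^{-1-2s}$ and apply (2.2) to $g$ and to $\langle v\rangle^{-2}\varphi$, which costs a factor $\langle v_*\rangle^2$. Integrating against $|f_*|\,dv_*$ and using Cauchy–Schwarz and Fubini gives the lemma. ∎

In the Boltzmann case we deduce
$$\int BW^{-20}(\varphi'-\varphi)^2\lesssim\|\varphi\|_{s,-2}^2.\tag{2.3}$$
Indeed, with $p=\langle v\rangle^{-20}$, the left side equals $\langle Q(p,p),\varphi^2\rangle-2\langle Q(p,p\varphi),\varphi\rangle$. Lemma 3 bounds the second term. The function $\sigma\mapsto p'p_*'$ has $C^2$ norm $\lesssim(1+|v|^2+|v_*|^2)^{-9}$. Hence $|Q(p,p)|\lesssim\langle v\rangle^{-4}$, which bounds the first term.

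**Lemma 4.** If $j\ge0$ and $|\psi|+|\nabla\psi|+|\nabla^2\psi|\le\langle v\rangle^j$, then
$$\|\psi Q(f,g)-Q(f,\psi g)\|_{-s,2}\lesssim_j\{f,g\}_{j+20}.$$

*Proof.* For Landau, the commutator tested against $\varphi$ equals
$$\int g\,\big[2\bar a\nabla\psi\cdot\nabla\varphi+(2\bar b\cdot\nabla\psi+\bar a:\nabla^2\psi)\varphi\big],$$
and (2.1) applies.

For Boltzmann it equals $\int Bf_*g(\psi'-\psi)\varphi'$. Taylor's formula gives
$$|\psi'-\psi|\lesssim\theta W^{j+1},\qquad \Big|\int b\,(\psi'-\psi)\,d\sigma\Big|\lesssim W^{j+2}.$$
Write $\varphi'=\varphi+(\varphi'-\varphi)$ and use (2.3). We obtain the bound
$$\iint|v-v_*|^\gamma W^{j+2}|f_*g\varphi|+\Big(\iint|v-v_*|^\gamma W^{2j+22}f_*^2g^2\Big)^{1/2}\|\varphi\|_{s,-2}.$$
This suffices, because $|v-v_*|^\gamma W^{-16}$ is integrable in each variable, uniformly in the other. ∎

**Lemma 5.** There are $N\ge40$ and $c>0$ such that the following holds with $k=2N+200$. Let $|F-\mu|_k$ and $|G-\mu|_k$ be small, with $F\ge0$ in the Boltzmann case, and let $h=F-G$. Let $w>0$ be smooth, and equal to a constant multiple of $\langle v\rangle^N$ for large $|v|$. Then $u=wh$ satisfies
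$$\langle Q(F,h)+Q(h,G),wu\rangle\le-c\|u\|_{s,-2}^2+C_w\big(\|u\|_{L^2}^2+\rho[h]^2\|G-\mu\|_{s,N+8}^2\big).$$

*Proof.* Constants without a subscript are independent of $N$ and $w$.

*First term, Boltzmann.* With $\Delta=w'/w-1$, it equals $\langle Q(F,u),u\rangle+\int BF_*\Delta\,uu'$. We have
$$\Delta uu'\le\tfrac38(u'-u)^2+(\Delta+\tfrac23\Delta^2)u^2 .$$
With $V(v)=\iint BF_*(\Delta+\frac23\Delta^2)\,d\sigma\,dv_*$, (K1) therefore gives
$$\langle Q(F,h),wu\rangle\le-\tfrac14\mathcal D_F(u)+C\|u\|_{0,\gamma/2}^2+\int Vu^2.\tag{2.4}$$
The function $\sigma\mapsto w'/w$ has $C^2$ norm at most $C_w\langle v_*\rangle^N$. So the azimuthal average of $\Delta+\frac23\Delta^2$ is $O_w(\theta^2\langle v_*\rangle^{2N})$. As $|v|\to\infty$, $\Delta\to\cos^N(\theta/2)-1$. Dominated convergence gives, uniformly in $F$,
$$V\le-\tfrac15\lambda_N\langle v\rangle^\gamma+C_w,\qquad\lambda_N=\int b\,\big(1-\cos^N(\theta/2)\big)\,d\sigma.\tag{2.5}$$
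Here the region $|v-v_*|<1$ contributes only $O_w(\langle v\rangle^{2N-k})$. Note that $\lambda_N\to\infty$ as $N\to\infty$.

*First term, Landau.* Now (2.4) holds with $V=\bar a\nabla\log w\cdot\nabla\log w+\bar b\cdot\nabla\log w$ and $\bar a=a*F$. Since $a(v-v_*)v=a(v-v_*)v_*$, we have $\bar av\cdot v=O(\langle v\rangle^{\gamma+2})$. Also $\bar b\cdot v\sim-2|v|^{\gamma+2}\int F$. So the inequality in (2.5) holds with $\lambda_N=N$.

*Second term.* We claim that
$$\langle Q(h,G),wu\rangle\le C_w\big(\rho[h]\|G\|_{s,N+8}+\|u\|_{L^2}\big)\|u\|_{s,\gamma/2}+C\|u\|_{0,\gamma/2}^2.\tag{2.6}$$
For Landau this follows directly from (2.1). For Boltzmann, Lemma 3 bounds $\langle Q(h,wG),u\rangle$, and there remains $\int Bh_*G(w'-w)u'$.

Where $\theta\le\langle v_*\rangle^{-1/2}$, the segment $[v,v']$ lies in the ball of radius $C\langle v\rangle\langle v_*\rangle^{1/2}$ about the origin. The proof of Lemma 4 bounds this part by $C_w\|h\|_{0,N/2+20}\|u\|_{s,-2}$.

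Elsewhere, $\langle v'\rangle\le3\langle v\rangle+\sin(\theta/2)\langle v_*\rangle$ gives
$$|w'-w|\le2\sin^N(\theta/2)\,w_*+C_w\langle v\rangle^N\le\theta^{10}\big(Cw_*+C_w\langle v\rangle^N\langle v_*\rangle^5\big).$$
The change of variables $v_*\mapsto v'$ costs a factor $\sin^{-3-\gamma}(\theta/2)$. So Cauchy–Schwarz gives
$$\int B\theta^{10}|f_*gu'|\le C|g|_8\|f\|_{0,\gamma/2}\|u\|_{0,\gamma/2},$$
and (2.6) follows.

Finally, choose $N$ so that $\lambda_N/5$ exceeds the sum of the constants $C$. Conclude with (K1), Young's inequality and $\rho[h]\le C_w\|u\|_{L^2}$. ∎

From now on $N$ and $k$ are fixed.

## 3. Transport estimates

Let $\delta$ be the signed distance to $\partial\Omega$, positive inside. Extend $n$ to a $C^1$ field equal to $-\nabla\delta$ near $\partial\Omega$. Fix $\chi\in C_c^\infty(B_2;[0,1])$ with $\chi=1$ on $B_1$, and put $\chi_R=\chi(\cdot/R)$. Fix a smooth $H:\mathbb R\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$.

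For $I=[t_1,t_2]$, let $\mathcal W(I)$ consist of the functions $u$ on $I\times\Omega\times\mathbb R^3$ with
$$\langle v\rangle^3u\in L^\infty,\qquad u\in L^2_{t,x}H^s_v,\qquad Yu\in L^2_{t,x}H^{-s}_v .$$
Time integrals below, including those over $\Sigma$, are taken over $I$.

### 3.1 Traces

The first lemma is standard; compare [Mi].

**Lemma 6.** Each $u\in\mathcal W(I)$ lies in $C(I;L^2)$ and has a trace on $\Sigma$, which inherits its weighted sup bounds. If $\omega\in C^1$ and $\omega$, $\nabla_v\omega$, $\langle v\rangle^{-2}Y\omega$ are bounded, then
$$\Big[\int\omega u^2\,dx\,dv\Big]_{t_1}^{t_2}+\int_\Sigma\omega u^2\,v\cdot n=2\int\langle Yu,\omega u\rangle+\int u^2Y\omega.\tag{3.1}$$

*Proof.* Cut off in $v$ and localize in $(t,x)$. Translate inward and mollify in $(t,x)$; these two operations commute with $Y$. Then mollify in $v$. This gives smooth $u_i$, with uniform weighted sup bounds, such that $u_i\to u$ in $L^2H^s$ and $Yu_i\to Yu$ in $L^2H^{-s}$.

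Apply (3.1) to $u_i-u_j$ with $\omega=(t-t_1)(t_2-t)\,v\cdot n\,\langle v\rangle^{-2}$. The traces converge locally in measure, and hence in $L^2(|v\cdot n|)$ by dominated convergence. The choice $\omega=1$ then gives convergence in $C(I;L^2)$, and (3.1) passes to the limit. ∎

Put
$$\mathcal K(u)=\sup_I\|u\|_{L^2_{x,v}}^2+\int_I\!\int_\Omega\big(\|u\|_{s,2}^2+\|Yu\|_{H^{-s}}^2\big).$$
For bounded velocities, the next estimate is proved in [NV]. We give a short proof of the weighted form we need.

**Lemma 7.** If $s=1$ and $u\in\mathcal W(I)$, then $\int_\Sigma u^2|v\cdot n|\lesssim\mathcal K(u)$.

*Proof.* We may assume that $u$ is supported near $\partial\Omega$. For $\kappa>0$ set
$$d=(\delta+\kappa)^{1/3},\qquad y=\frac{v\cdot n}{d},\qquad \mathcal H=\int u^2d^{-2}\mathbf 1_{|y|\le2}<\infty .$$
Then $Yy=y^2/(3d^2)+O(|v|^2/d)$. If $\Psi'$ is supported in $[-2,2]$, (3.1) with $\omega=\Psi(y)$ gives
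$$\int_\Sigma u^2\Psi(y)\,v\cdot n-\frac13\int u^2d^{-2}y^2\Psi'(y)=O\big(\mathcal K+\sqrt{\mathcal K\mathcal H}\big).\tag{3.2}$$

First take $0\ne\Psi\in C_c^\infty(-2,2)$ with $y\Psi\ge0$. The boundary term is nonnegative, and $\Theta=-y^2\Psi'$ has positive integral. Poincaré's inequality gives
$$\int_{-2}^2U^2\le C\int\Theta U^2+C'\int_{-2}^2(U')^2 .$$
Applying this in the variable $y$ yields $\mathcal H\lesssim\mathcal K+\sqrt{\mathcal K\mathcal H}$, so $\mathcal H\lesssim\mathcal K$.

Now take for $\Psi$ a smoothed sign function in (3.2), and let $\kappa\to0$. ∎

### 3.2 A kinetic Hardy inequality

Let $\mathsf A=(-\Delta_v)^s$.

**Lemma 8.** Let $p,q$ be smooth, with bounded derivatives, and bounded above and below by positive constants. Suppose $(-Y+\mathsf A)p=(Y+\mathsf A)q=m\ge0$. Then, for $u\in\mathcal W(I)$,
$$\int\frac{m\,u^2}{p+q}\le\|u(t_1)\|_{L^2}^2+\int_{\Sigma_-}u^2|v\cdot n|+C_s\int\big(\|u\|_{H^s}^2+\|Yu\|_{H^{-s}}^2\big).$$

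*Proof.* Let $X=p+q$ and $\omega=p/X\in(0,1)$. Then
$$\frac mX=-Y\omega+\frac{q\mathsf Ap+p\mathsf Aq}{X^2}.\tag{3.3}$$
Write $[u]=\|\mathsf A^{1/2}u\|_{L^2_v}$. We claim that for each $(t,x)$ there is $Z\ge0$ with
$$\int u^2\,\frac{q\mathsf Ap+p\mathsf Aq}{X^2}\,dv\le\tfrac32[u]^2-Z,\qquad[\omega u]^2\le2[u]^2+2Z.\tag{3.4}$$

Let $s=1$. Put $\Xi=(q|\nabla p|^2+p|\nabla q|^2)/X^3$ and $Z=\int u^2\Xi$. Integration by parts shows that the first integral in (3.4) equals
$$\int2u\nabla u\cdot\frac{q\nabla p+p\nabla q}{X^2}-2Z .$$
Both claims follow from $|q\nabla p\pm p\nabla q|^2\le X^4\Xi$.

Let $s<1$. In this paragraph primes denote evaluation at an independent velocity $v'$, and $d\pi=c_s|v-v'|^{-3-2s}dv\,dv'$. The first integral in (3.4) equals $\iint E\,d\pi$, where
$$E=\Big(\frac{u^2q}{X^2}-\frac{u'^2q'}{X'^2}\Big)(p-p')+\Big(\frac{u^2p}{X^2}-\frac{u'^2p'}{X'^2}\Big)(q-q').$$
Put $z=\omega(1-\omega)$ and $\beta=z+z'+(\omega-\omega')^2$. Expanding, and using the arithmetic–geometric mean inequality,
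$$\begin{aligned}E&=u^2\Big(2z-\beta\frac{X'}X\Big)+u'^2\Big(2z'-\beta\frac X{X'}\Big)\\&\le2(|u|-|u'|)(z|u|-z'|u'|)-2|uu'|(\omega-\omega')^2.\end{aligned}$$
Moreover,
$$\big|z|u|-z'|u'|\big|\le\tfrac14|u-u'|+|uu'|^{1/2}|\omega-\omega'|,\qquad|\omega u-\omega'u'|\le|u-u'|+|uu'|^{1/2}|\omega-\omega'|.$$
So (3.4) holds with $Z=\iint|uu'|(\omega-\omega')^2d\pi$.

Now multiply (3.3) by $u^2$, integrate, and use (3.1). By (3.4),
$$2\langle Yu,\omega u\rangle\le Z+C\big(\|u\|_{H^s}^2+\|Yu\|_{H^{-s}}^2\big),$$
and the two occurrences of $Z$ cancel. ∎

### 3.3 Hole filling in time

For $u$ defined for all $x\in\mathbb R^3$, let $U(t,\xi,\eta)$ be the Fourier transform of $u(t,x+tv,v)$. Set
$$\mathsf a(t)=\langle\eta-t\xi\rangle^{2s},\qquad A(\tau)=\tau(\langle\eta\rangle+\tau|\xi|)^{2s}.$$
Then $\|u\|_{L^2_xH^s}^2=\int\mathsf a|U|^2$ and $\|Yu\|_{L^2_xH^{-s}}^2=\int\mathsf a^{-1}|\partial_tU|^2$.

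If $I\subset[-2\tau,2\tau]$ has length $\tau$, then $\int_I\mathsf a\simeq A(\tau)$. Also $\sup_I|U|^2\le\int_I\mathsf a|U|^2\big/\int_I\mathsf a+2\int_I|U\partial_tU|$. Hence
$$\min(1,A(\tau))\sup_I|U|^2\lesssim\int_I\big(\mathsf a|U|^2+\mathsf a^{-1}|\partial_tU|^2\big)dt.\tag{3.5}$$

We consider functions that satisfy, for almost every $(t,x)$,
$$\langle Yu,u\rangle\le-\Lambda^{-1}\|u\|_{H^s}^2+\Lambda e^2,\qquad\|Yu\|_{H^{-s}}\le\Lambda(\|u\|_{H^s}+e),\tag{3.6}$$
where $\Lambda\ge1$ and $e=e(t,x)\ge0$. For any $\bar u$, this implies
$$2\langle Yu,u-\bar u\rangle\le-\Lambda^{-1}\|u\|_{H^s}^2+C\Lambda^3(\|\bar u\|_{H^s}^2+e^2).\tag{3.7}$$

**Lemma 9.** Let $\nu\in\mathbb N$, and let $u\in L^2((-2^\nu\tau,0)\times\mathbb R^3;H^s)$ satisfy (3.6). Then
$$\int_{-\tau}^0\!\int\|u\|_{H^s}^2+\int\min(1,A(\tau))|U(0)|^2\lesssim\Lambda^8\Big(\exp(-c\nu/\Lambda^6)\,\|u(-2^\nu\tau)\|_{L^2}^2+\|e\|_{L^2}^2\Big).$$

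*Proof.* Let $D(\sigma)=\int_{-\sigma}^0\int\|u\|_{H^s}^2$. Define $\bar u$ by the time-independent transform $\bar U=U(-\sigma)\mathbf 1_{A(\sigma)\le1}$, so that $Y\bar u=0$. By (3.5) on $[-2\sigma,-\sigma]$,
$$\|(u-\bar u)(-\sigma)\|_{L^2}^2+\int_{-\sigma}^0\!\int\|\bar u\|_{H^s}^2\lesssim\Lambda^2\big(D(2\sigma)-D(\sigma)+\|e\|_{L^2}^2\big).$$
Integrating (3.7) over $[-\sigma,0]$ gives $D(\sigma)\le C\Lambda^6(D(2\sigma)-D(\sigma)+\|e\|^2_{L^2})$. That is,
$$D(\sigma)\le\frac{C\Lambda^6}{1+C\Lambda^6}\big(D(2\sigma)+\|e\|^2_{L^2}\big).$$
Iterate this $\nu$ times, and use the energy bound $D(2^\nu\tau)\le\Lambda\|u(-2^\nu\tau)\|^2_{L^2}+\Lambda^2\|e\|^2_{L^2}$. This bounds $D(\tau)$. The second term is then bounded by (3.5) on $[-\tau,0]$. ∎

## 4. The dissipation does not concentrate

Let $G=\mu+g$ be a $(k,\varepsilon)$-solution and $m=\|g\|_{s,N+8}^2$. In the periodic cases we lift everything to $\mathbb R^3$. Write
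$$Z_r=(t_0-r,t_0)\times(B_r(x_0)\cap\Omega).$$

### 4.1 The local energy estimate

For smooth $\psi(t,x,v)$ with compact support in $v$, let
$$e_\psi(t,x)=\varepsilon\sup_v\,\langle v\rangle^{22-k}\sum_{j\le2}|\nabla_v^j\psi|.$$
Since $Yg=Q(G,g)+Q(g,\mu)$, Lemmas 3 and 4 give $\|\psi Yg-Q(G,\psi g)\|_{-s,2}\lesssim e_\psi$. By (K1) and Lemma 3,
$$\langle\psi Yg,\psi g\rangle\le-c\|\psi g\|_{s,-2}^2+Ce_\psi^2,\qquad\|\psi Yg\|_{H^{-s}}\lesssim\|\psi g\|_{s,8}+e_\psi.\tag{4.1}$$
In particular $\psi g\in\mathcal W([\tau,T])$ for $\tau>0$, so the trace exists.

Take $\psi=\psi(v)$ and apply (3.1) with $\omega=\chi((x-x_0)/r)$. For $r\le\min(1,t_0)$ this gives
$$\int_{Z_r}\|\psi g\|_{s,-2}^2\lesssim e_\psi^2r^4+\varepsilon^2r^3\int\psi^2\langle v\rangle^{1-2k}dv,\tag{4.2}$$
where the case $r=t_0$ follows by monotone convergence. Taking $\psi=\langle v\rangle^{k-22}\chi_R$ and $R\to\infty$, we get
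$$\int_{Z_r}\|g\|_{s,k-24}^2\lesssim\varepsilon^2r^3.\tag{4.3}$$
Hence $m\in L^1$. By (4.1), $\langle v\rangle^{k-32}g\in\mathcal W([0,T])$, so $g$ is continuous in $L^2$ down to $t=0$.

### 4.2 A logarithmic improvement

**Proposition 10.** There is $T_0\in(0,1]$, depending on $\Phi$ and $\varepsilon$, such that for $0<r\le t_0\le\min(T_0,T)$ and all $x_0$,
$$\int_{Z_r}m\le C\varepsilon^2r^3\big(1+\log(t_0/r)\big)^{-3}.$$
The constant $C$ is independent of $\Phi$ and $\varepsilon$.

*Proof.* Define $R$ by $\log(t_0/r)=R^{111}$. By (4.3) we may assume that $R$ is large. We will prove
$$\int_{Z_r}\|\chi_Rg\|_{H^s}^2\lesssim\varepsilon^2r^3R^{22-2k}.\tag{4.4}$$
Together with (4.3) this suffices, because $2(k-N-32)\ge333$ and
$$m\lesssim R^{2N+16}\|\chi_Rg\|_{H^s}^2+R^{2(N+32-k)}\|g\|_{s,k-24}^2 .$$

Put $K=\exp(R^{50})$ and $M=\exp(R^{55})$. Call a quantity *negligible* if it is at most $\varepsilon^2r^3K^C/M$ for a fixed $C$.

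We use transported cutoffs
$$\psi=\zeta(v)\,\chi\Big(\frac{x-x_0-(t-t_0)v}{\lambda}\Big),\qquad\operatorname{supp}\zeta\subset B_{4R},\quad\|\zeta\|_{C^2}\lesssim K^2,\quad r\le\lambda\le K^4r.$$
Since $Y\psi=0$, (4.1) shows that $u=\psi g$ satisfies (3.6) with $\Lambda=CR^8$ and $e=e_\psi$. Every time interval below lies within distance $2^{\nu+1}K^6r$ of $t_0$, where $\nu\le R^{110}+1$. So it lies in $(0,t_0]$, and
$$\|e_\psi\|_{L^2}^2\le\varepsilon^2(2^\nu K)^Cr^4\le\varepsilon^2r^3\exp(-R^{110}).$$

**Case 1: $\operatorname{dist}(x_0,\partial\Omega)\ge Kr$.** We may assume $x_0\in\Omega$. Take $\zeta=\chi_R$, $\lambda=3Rr$, $\tau=r$ and $\nu=\lceil R^{49}\rceil$. Then $\psi=\chi_R$ on $Z_r$, and the support of $\psi$ stays inside $\Omega$ for $t_0-2^\nu\tau\le t\le t_0$. Lemma 9 bounds the left side of (4.4) by $\varepsilon^2r^3R^C\exp(-cR)$.

**Case 2: $\operatorname{dist}(x_0,\partial\Omega)<Kr$.** Let $n_0$ be the normal at the nearest boundary point. Put $\nu=\lceil R^{110}\rceil$ and $\tau=K^6r$. Since $r\le\exp(-R^{111})$ and $\partial\Omega$ is $C^2$,
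$$|\delta(x)+(x-x_0)\cdot n_0|\le2Kr,\qquad|n(x)-n_0|\le K^{-3}\qquad\text{for }|x-x_0|\le2^\nu K^7r.\tag{4.5}$$
Split $\chi_R=\chi_R\zeta_++\zeta_-+\zeta_0$, where
$$\zeta_+=\chi_{2R}\,H(4Kv\cdot n_0),\qquad\zeta_-=\chi_R\,H(-Kv\cdot n_0).$$

*Grazing velocities.* The function $\zeta_0$ is supported in $|v\cdot n_0|\le2/K$. So (4.2) gives
$$\int_{Z_r}\|\zeta_0g\|_{H^s}^2\lesssim\varepsilon^2r^3R^4/K .$$

*Outgoing velocities.* Let $\psi_+$ be the cutoff with $\zeta=\zeta_+$ and $\lambda=K^4r$. Put $u_+=\psi_+g$ and $t_1=t_0-\tau$. By (4.5), the support of $\psi_+$ lies inside $\Omega$ for $t_1-2^\nu\tau\le t\le t_1$. Lemma 9, with time origin $t_1$, gives
$$\int\min(1,A(\tau))\,|\widehat{u_+}(t_1)|^2\le\varepsilon^2r^3K^C\exp(-cR^{62}).\tag{4.6}$$

Define $\ell$ by $\ell^{2s}=M\tau$, so that $\ell\le t_0^{1/2}\exp(-R^{110})$. Mollify $u_+(t_1)$ at scale $\ell$ in $v$ and at scale $\tau\ell$ in $x$. Let $\bar u_+$ be the free transport of the result. The mollifier $\Theta$ satisfies $|1-\widehat\Theta|^2\lesssim M\min(1,A(\tau))$. By (4.6), $\|(u_+-\bar u_+)(t_1)\|_{L^2}^2$ is negligible.

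On $[t_1,t_0]$ we have
$$|\bar u_+|+\ell|\nabla_v\bar u_+|+r\ell|\nabla_{t,x}\bar u_+|\le\varepsilon K^C.\tag{4.7}$$
By interpolation, $\int_{t_1}^{t_0}\int\|\bar u_+\|_{H^s}^2\le\varepsilon^2K^Cr^4\ell^{-2s}$, which is negligible.

By (4.5), both $u_+$ and $\bar u_+$ vanish on $\Sigma_-$ for these times. Apply (3.1) to $u_+-\bar u_+$ with $\omega=1$, and use (3.7). We find that, over $[t_1,t_0]$,
$$\iint\|u_+\|_{H^s}^2+\int_{\Sigma_+}(u_+-\bar u_+)^2|v\cdot n|\quad\text{is negligible.}\tag{4.8}$$
Since $\psi_+=\zeta_+$ on $Z_r$, this handles the outgoing part.

*Incoming velocities.* Let $\psi_-$ be the cutoff with $\zeta=\zeta_-$ and $\lambda=3Rr$. Put $u_-=\psi_-g$ and $I_-=[t_0-K^3r,t_0]$. By (4.5), each characteristic in the support of $\psi_-$ is outside $\overline\Omega$ at the start of $I_-$. Along it, $\delta$ increases at rate at least $1/(2K)$, so it enters $\Omega$ at most once during $I_-$. The divergence theorem gives
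$$\int_{\Sigma_-}\psi_-^2|v\cdot n|=\iint_{\Omega\times\mathbb R^3}\psi_-(t_0)^2\lesssim R^6r^3.\tag{4.9}$$

The boundary condition reads $g=\mathcal Rg+\phi$, where $\phi=\Phi-(1-\alpha_1-\alpha_2)\mu$. This forces $|\phi|\lesssim\varepsilon$. Extend $\phi$ to a Hölder function on $\mathbb R^7$ with the same bound, and let $\phi_\ell$ be its mollification at scale $\ell$. By the bound on $\ell$, we can choose $T_0$ so that $|\phi-\phi_\ell|\le\varepsilon/K$ for all $R\ge1$.

Let $\bar g=\mathcal R\bar u_++\phi_\ell$. It satisfies the bounds (4.7) on the relevant part of the boundary. Define
$$\bar u_-(t,x,v)=\psi_-(t,x,v)\,\bar g(t_b,x_b,v),$$
where $(t_b,x_b)$ is the entry point of the characteristic through $(t,x,v)$. Then $\bar u_-$ is Lipschitz and $Y\bar u_-=0$. The implicit function theorem gives $|\nabla_v(t_b,x_b)|\le K^5r$. Hence $|\bar u_-|+\ell|\nabla_v\bar u_-|\le\varepsilon K^C$, and $\int_{I_-}\int_\Omega\|\bar u_-\|_{H^s}^2$ is negligible as before.

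Wherever $t\in I_-$ and $\psi_-(t,x,\cdot)\ne0$, we have $\psi_+(t,x,\cdot)=\zeta_+$. Thus, on $\Sigma_-$,
$$u_--\bar u_-=\psi_-\big[\mathcal R(u_+-\bar u_+)+\mathcal R((1-\zeta_+)g)+(\phi-\phi_\ell)\big].$$
The first term has negligible squared norm in $L^2(|v\cdot n|)$, by (4.8). In the second term the specular part vanishes, because $\zeta_+=1$ at the reflected velocity. Its diffuse part involves only grazing or large velocities, so it is $O(\varepsilon/K+\varepsilon R^{4-k})$. With (4.9),
$$\int_{\Sigma_-}(u_--\bar u_-)^2|v\cdot n|\lesssim\varepsilon^2r^3R^{14-2k}.$$

Both $u_-$ and $\bar u_-$ vanish at the start of $I_-$. So (3.1) and (3.7) give
$$\int_{I_-}\!\int_\Omega\|u_-\|_{H^s}^2\lesssim\varepsilon^2r^3R^{22-2k}.$$
Since $\psi_-=\zeta_-$ on $Z_r$, (4.4) follows. ∎

## 5. Proof of Theorem 1

Let $h=F-G$, so that
$$Yh=Q(F,h)+Q(h,G),\qquad h=\mathcal Rh\ \text{ on }\Sigma_- .$$
Put $u=\langle v\rangle^{15}h$.

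Choose a smooth concave function $\Xi$ with $\Xi(y)=y$ for $y\le1$ and $\Xi$ constant for $y\ge2$. For $L\ge1$ set
$$w=L\langle v\rangle^N\,\Xi\big(L^{-1}\langle v\rangle^{-N}\mu^{-1/2}\big).$$
Uniformly in $L$, we have $\langle v\rangle^N\lesssim w\le\mu^{-1/2}$ and $|\nabla\log w|\lesssim\langle v\rangle$. Hence $\|h\|_{s,35}\lesssim\|wh\|_{s,-2}$. Also $w\to\mu^{-1/2}$ as $L\to\infty$.

Define the finite quantities
$$E(t)=\|wh(t)\|_{L^2}^2,\qquad\mathcal N(I)=\sup_IE+\int_I\!\int_\Omega\|h\|_{s,35}^2,\qquad\mathcal M(I)=\int_I\!\int_\Omega\rho[h]^2m .$$
We will choose $L$ large, then $\varepsilon$ small, then $T_0\le T$ small. Until these choices are made, only constants written $C_L$ depend on $L$. All intervals lie in $[0,T_0]$ until the end of the proof.

**Step 1: traces.** Lemmas 3 and 4 give $\|Yu\|_{H^{-s}}^2\lesssim\|h\|_{s,35}^2+\rho[h]^2m$. We claim that
$$\int_\Sigma u^2|v\cdot n|\lesssim\mathcal K(u)\lesssim\mathcal N+\mathcal M.\tag{5.1}$$
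Only the first inequality needs proof, and for Landau it is Lemma 7.

For Boltzmann, (3.1) with $\omega=v\cdot n\,\langle v\rangle^{-2}$ gives $\int_I\int_{\partial\Omega}\widetilde h^2\lesssim\mathcal K(u)$. Write $T_\pm=\int_{\Sigma_\pm}u^2|v\cdot n|$. The choice $\omega=1$ gives $T_+-T_-\lesssim\mathcal K(u)$. Convexity gives
$$T_-\le(\max\alpha_1)\,T_++C\iint\widetilde h^2 .$$
Since $\max\alpha_1<1$, (5.1) follows.

**Step 2: energy.** At a boundary point, let $\|f\|_\pm^2=\int_{\pm v\cdot n>0}w^2f^2|v\cdot n|\,dv$. Convexity and $w^2\mu\le1$ give
$$\|\mathcal Rh\|_-^2\le\alpha_1\|h\|_+^2+\alpha_2\sqrt{2\pi}\,\widetilde h^2 .$$
Moreover $\widetilde h^2\le\|h\|_+^2\int_{v\cdot n>0}w^{-2}\,v\cdot n\,dv$, and the last integral tends to $(2\pi)^{-1/2}$ as $L\to\infty$. Hence
$$\|h\|_-^2\le\|h\|_+^2+o(1)\,\widetilde h^2\qquad(L\to\infty).$$
Now use (3.1), Lemma 5 and (5.1). Given $\kappa>0$, for $L$ large and $T_0$ small we obtain, on $I=[t_1,t_2]$,
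$$E(t_2)+c\int_I\!\int_\Omega\|h\|_{s,35}^2\le E(t_1)+\kappa\,\mathcal N(I)+C_L\mathcal M(I).\tag{5.2}$$
For small $\kappa$ this implies
$$\mathcal N(I)\le CE(t_1)+C_L\mathcal M(I).\tag{5.3}$$

**Step 3: the key estimate.** We claim that, for $I=[d,t_2]$ with $0<d<t_2\le2d$,
$$\mathcal M(I)\lesssim\varepsilon^2\Big(\|u(d)\|_{L^2}^2+\int_{\Sigma_-}u^2|v\cdot n|+\int_I\!\int_\Omega\big(\|u\|_{H^s}^2+\|Yu\|_{H^{-s}}^2\big)\Big).\tag{5.4}$$

Let $m_1$ be a mollification of $m\mathbf 1_{I\times\Omega}$ at a scale smaller than $d$. By Proposition 10, every cylinder of radius $r\le d$ has $m_1$-mass $\lesssim\varepsilon^2r^3(1+\log(d/r))^{-3}$.

Let $\Pi_\tau$ be the radially decreasing probability density on $\mathbb R^3$ with characteristic function $\exp(-\tau^{1+2s}|\xi|^{2s}/(1+2s))$. For $\kappa_1>0$ define
$$p,\ q=\kappa_1+\int_0^\infty\big(\Pi_\tau*m_1(t\pm\tau)\big)(x\pm\tau v)\,d\tau ,$$
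with the upper sign for $p$. A Fourier transform in $x$ and an integration by parts in $\tau$ show that
$$(-Y+\mathsf A)p=(Y+\mathsf A)q=m_1 .$$

Let $X=p+q$. Fix $t\in I$ and $x$. We estimate the integral of $X-2\kappa_1$ over a velocity ball $B_\lambda(v_0)$ with $\lambda=2^{-j}\le1$. Only $\tau\le2d$ contributes.

For $\tau\in[\sigma,2\sigma]$ with $\sigma=2^{-i}d$, we have $\Pi_\tau\lesssim\Pi_{2\sigma}$. For each $y$, a change of variables bounds
$$\int_{\sigma\le|\tau|\le2\sigma}\int_{B_\lambda(v_0)}m_1(t+\tau,x-y+\tau v)\,dv\,d\tau$$
by $\sigma^{-3}$ times the $m_1$-mass of a tube of duration $4\sigma$, radius $2\lambda\sigma$ and velocity $v_0$. This tube is covered by $C\langle v_0\rangle^3/\lambda$ cylinders of radius $\lambda\sigma$. Therefore
$$\int_{B_\lambda(v_0)}(X-2\kappa_1)\,dv\lesssim\varepsilon^2\langle v_0\rangle^3\lambda^2\sum_{i\ge0}(1+i+j)^{-3}.$$
Since $\sum_{i,j}(1+i+j)^{-3}<\infty$, summing over unit balls and over dyadic balls around $v$ gives
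$$\sup_v\int X_*\,(1+|v-v_*|^{-1})^2\langle v_*\rangle^{-10}dv_*\lesssim\varepsilon^2+\kappa_1 .$$

Take $\kappa_1=\varepsilon^2$. Cauchy–Schwarz gives $\rho[h]^2\lesssim\varepsilon^2\int u^2X^{-1}dv$. Multiply by $m_1$ and apply Lemma 8. Removing the mollification by Fatou's lemma proves (5.4).

**Step 4: positive times.** On the intervals of Step 3, (5.1) and (5.4) give $\mathcal M\lesssim\varepsilon^2(\mathcal N+\mathcal M)$. For small $\varepsilon$, (5.3) then gives $\mathcal N\lesssim E(d)$. So (5.2) yields
$$E(t_2)\le(1+C\kappa+C_L\varepsilon^2)E(d).$$
Fix $\kappa$, then $L$, then $\varepsilon$, so that this factor is at most $2^{1/4}$. Iterating,
$$E(t_2)\le(2t_2/t_1)^{1/4}E(t_1)\qquad(0<t_1\le t_2\le T_0).\tag{5.5}$$

**Step 5: the initial layer.** Fix $t\le T_0$ and $J\in\mathbb N$. Let $d$ range over $2^{-j}t$ for $1\le j\le J$, and put
$$\mathcal E=\int_0^t\!\int_\Omega\big(\|u\|_{H^s}^2+\|Yu\|_{H^{-s}}^2\big).$$
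We claim that
$$\sum_d\|u(d)\|_{L^2}^2\lesssim J\|u(0)\|_{L^2}^2+\mathcal E+\sqrt t.\tag{5.6}$$

Let $\omega(\tau,x)=H(\delta(x)/\sqrt\tau)$, with $\omega=1$ on the torus. The pointwise bound on $h$ gives
$$\|(1-\omega)u(\tau)\|_{L^2}^2\lesssim\sqrt\tau,\qquad\|uY\omega(\tau)\|_{L^2}\lesssim\tau^{-3/4}.$$
Extend $\omega u$ and $uY\omega$ by zero. Let $U$ and $P$ be their transforms as in §3.3, using Fourier series in the periodic variables. Solve $\partial_\tau V+\mathsf aV=P$ with $V(0)=0$. The energy identity gives
$$\|V(\tau)\|_{L^2}^2+\int_0^\tau\|\sqrt{\mathsf a}\,V\|_{L^2}^2\lesssim\sqrt\tau .$$
Put $U_1=U-V$ and
$$\mathsf e(\xi,\eta)=\int_0^t\big(\mathsf a|U_1|^2+\mathsf a^{-1}|\partial_\tau U_1|^2\big)d\tau,\qquad\text{so that}\qquad \int\mathsf e\lesssim\mathcal E+\sqrt t.$$

Fix a frequency $(\xi,\eta)$. By (3.5) on the intervals $[d,2d]$, the sum of $|U_1(d)|^2$ over those $d$ with $A(d)\ge1$ is $\lesssim\mathsf e$. For the other $d$, Cauchy–Schwarz gives
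$$|U_1(d)|^2\lesssim|U(0)|^2+A(d)\,\mathsf e .$$
Since $A(d/2)\le A(d)/2$, these terms sum to $\lesssim J|U(0)|^2+\mathsf e$. Integrating in frequency proves (5.6).

Now sum (5.4) over the intervals $[d,2d]$. The boundary terms add up to $O(t)$, because the trace is bounded. On $[0,2^{-J}t]$ use $\rho[h]\lesssim1$. With $\mathcal M$ and $\mathcal N$ taken over $[0,t]$, this gives
$$\mathcal M\lesssim\int_0^{2^{-J}T}\!\!\int_\Omega m+\varepsilon^2\big(JE(0)+\mathcal N+\mathcal M+\sqrt t\big).$$
By (5.3), the terms $\mathcal N$ and $\mathcal M$ on the right can be absorbed if $\varepsilon$ is small. Writing $\Theta$ for the infimum in (1.3), we obtain
$$E(t)\lesssim\Theta+\sqrt t\qquad(0\le t\le T_0).\tag{5.7}$$

**Conclusion.** By (5.5) and (5.7),
$$\sup_{[0,T_0]}E\lesssim t^{-1/4}\,\Theta+t^{1/4}\qquad\text{for every }t\in(0,T_0].$$
If $F(0)=G(0)$, then $\Theta=0$, and letting $t\to0$ gives $E=0$ on $[0,T_0]$. If $\Theta>0$, take $t=\min(T_0,\Theta^2)$. Since $E$ is bounded, this gives $\sup_{[0,T_0]}E\lesssim\Theta^{1/2}$.

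Finally, apply (5.5) with the time origin shifted by multiples of $T_0/2$. This extends the bound to $[0,T]$ and proves (1.3). ∎
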